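\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cb}{\mathbb C}
\newcommand{\oc}{\mathcal O}
\newcommand{\ec}{\mathcal E}
\newcommand{\ol}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ddb}{i\partial\overline\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Solving $\dbar$ with prescribed support and Serre's question on complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The subject of this paper is the characterization of Stein manifolds by their Dolbeault cohomology. By Cartan's Theorem B, the groups $H^{p,q}(X)=H^q(X,\Omega^p_X)$ of a Stein manifold $X$ vanish for $q\geq1$. In 1953 Serre \cite{Se1} asked about the converse:

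\smallskip
{\sl Let $X$ be a complex manifold such that $H^{p,q}(X)=0$ for all $p\geq0$ and all $q\geq1$. Is $X$ a Stein manifold?}
\smallskip

The hypothesis excludes compact manifolds, so the answer is yes for curves. We settle the next case, that of dimension two. In what follows a \emph{surface} is a connected, second countable complex manifold of dimension $2$. No algebraicity, compactification or convexity is assumed.

The answer is known to be positive for open subsets of Stein manifolds \cite{La} and for increasing unions of Stein manifolds \cite{Mar,Sil}. In these cases many holomorphic functions are given in advance on each relatively compact subset. Peternell \cite{Pe} studied the question for surfaces and raised its algebraic analogue, which was investigated by Mohan Kumar \cite{Ku} for surfaces and by Zhang \cite{Zh1} for threefolds. Serre's question is recorded as open even for surfaces in \cite{Zh2}. The difficulty is that the hypothesis does not visibly produce a single nonconstant holomorphic function. Our main result is the following.

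\begin{thm}\label{main}
A non-compact surface $X$ is Stein if and only if $H^{1,1}(X)=H^{2,1}(X)=0$. In particular, Serre's question has a positive answer in dimension two.
\end{thm}

We deduce it from a more general criterion. Vector bundles are always of positive rank.

\begin{thm}\label{general}
For a non-compact surface $X$ the following assertions are equivalent:

(i) $X$ is Stein;

(ii) $X$ carries no nonzero closed positive $(1,1)$-current with compact support, and $\dim H^1(X,E)<\infty$ for at least one holomorphic vector bundle $E$ on $X$.
\end{thm}

In two situations a single Dolbeault group is enough.

\begin{cor}\label{single}
(i) A non-compact K\"ahler surface $X$ is Stein if and only if $H^{1,1}(X)=0$.

(ii) A contractible surface $X$ is Stein if and only if $H^{0,1}(X)=0$.
\end{cor}

An open subset of a surface is called \emph{locally pseudoconvex} if its intersection with every coordinate ball is pseudoconvex. The proof of Theorem \ref{general} rests on two independent results. The first one converts cohomological information into convexity.

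\begin{thm}\label{exhaustion}
Let $X$ be a non-compact surface such that $\dim H^1(X,E)<\infty$ for some holomorphic vector bundle $E$. Then $X$ is the union of locally pseudoconvex domains $D_1\Subset D_2\Subset\cdots$.
\end{thm}

\begin{thm}\label{alternative}
Let $X$ be a non-compact surface, $D\Subset X$ a locally pseudoconvex domain and $U\Subset D$ an open set. If $D$ carries no nonzero closed positive $(1,1)$-current with compact support, then there is a smooth strictly plurisubharmonic function on $U$.
\end{thm}

The idea behind Theorem \ref{exhaustion} comes from Laurent-Thi\'ebaut and Shaw \cite{LS}. They observe that analytic continuation prescribes the support of a solution of $\dbar$ with data of degree one (Propositions 1.1 and 2.8 there). They then combine cohomology with prescribed support, Serre duality and Laufer's Bochner--Martinelli argument to recognize pseudoconvexity of a given Lipschitz domain in $\cb^2$ (Theorem 2.14 there). On an abstract surface there is no given domain to test. We construct one, as the set on which an a priori estimate for $\dbar$ holds.

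For Theorem \ref{alternative}, the Hahn--Banach theorem gives in general only a $\pa\dbar$-closed positive current as an obstruction; see \cite{HL,Sib}. To obtain a closed one, we adapt to locally pseudoconvex domains the Hodge index argument which Buchdahl \cite{Bu} and Lamari \cite{Lam} used on compact surfaces.

The paper is organized as follows. In section 1 we solve $\dbar$ with prescribed support and derive approximation properties. Theorem \ref{exhaustion} is proved in section 2 and Theorem \ref{alternative} in section 3. In section 4 we prove Theorems \ref{main} and \ref{general} and Corollary \ref{single}. We end with some remarks on the hypotheses.

\section{Support of the solutions and approximation}

Throughout the paper $X$ is a non-compact surface and $E$ is a holomorphic vector bundle on $X$, equipped with a Hermitian metric. For an open set $G\subset X$, let $\ec^q(G)$ be the Fr\'echet space of smooth $E$-valued $(0,q)$-forms on $G$, and let $Z^1(G)\subset\ec^1(G)$ be the subspace of $\dbar$-closed forms. We write $\|\cdot\|_{m,L}$ for a $C^m$ norm on a compact set $L$. The dual of $\ec^q(G)$ is the space of $E^*$-valued $(2,2-q)$-currents with compact support in $G$. Since $X$ is connected and non-compact, Malgrange's theorem \cite{Mal} states that
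\begin{equation}\label{top}
\dbar:\ec^1(X)\to\ec^2(X)\quad\text{is surjective.}
\end{equation}

We say that an open set $G$ is \emph{full} if $X\setminus G$ has no compact connected component. Every compact set is contained in a relatively compact full open set: take a smoothly bounded, relatively compact domain containing it, and add the compact components of the complement.

\begin{prop}\label{support}
Let $G$ be full and let $t$ be an $E^*$-valued $(2,1)$-current with compact support in $G$ which vanishes on $Z^1(X)$. Then $t=\dbar w$ for an $E^*$-valued $(2,0)$-current $w$ with compact support in $G$.
\end{prop}

\begin{proof}
By \eqref{top} and the open mapping theorem, $\dbar$ identifies $\ec^1(X)/Z^1(X)$ with $\ec^2(X)$. Hence $t=\dbar w$ for some $w$ with compact support in $X$. The current $w$ is holomorphic on $X\setminus\supp t$. By analytic continuation it vanishes on each component of this set which is not relatively compact. Every component of $X\setminus G$ is closed and non-compact, so it lies in such a component. Therefore $\supp w\subset G$.
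\end{proof}

\begin{cor}\label{runge}
(i) If $G$ is full, the restrictions of the elements of $Z^1(X)$ are dense in $Z^1(G)$.

(ii) If $H^{2-p,1}(X)=0$, every $\dbar$-closed $(p,1)$-current with compact support is equal to $\dbar w$ for a $(p,0)$-current $w$ with compact support.
\end{cor}

\begin{proof}
By Proposition \ref{support}, a continuous linear form on $\ec^1(G)$ which vanishes on $Z^1(X)$ vanishes on $Z^1(G)$. So (i) follows from the Hahn--Banach theorem. For (ii), which is a case of Serre duality \cite{Se2}, take $G=X$ and $E=\Omega_X^{2-p}$. Every element of $Z^1(X)$ is then exact, and is annihilated by a closed current with compact support.
\end{proof}

\begin{prop}\label{finite}
Assume that $\dim H^1(X,E)<\infty$.

(i) For every compact set $K$ there are a compact set $K'\supset K$, an integer $m$ and a constant $C$ such that
\begin{equation}\label{estimate}
\inf_{h\in H^0(X,E)}\|u-h\|_{0,K}\leq C\|\dbar u\|_{m,K'},\qquad u\in\ec^0(X).
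\end{equation}

(ii) Every holomorphic section of $E$ near $K'$ is a uniform limit on $K$ of elements of $H^0(X,E)$.

(iii) If $G$ is full and $f\in Z^1(G)$, there are $\nu\in Z^1(X)$ and $u_j\in\ec^0(X)$ such that $\dbar u_j\to f-\nu$ in $\ec^1(G)$.
\end{prop}

\begin{proof}
The range of $\dbar:\ec^0(X)\to Z^1(X)$ has finite codimension, hence is closed, and (i) follows from the open mapping theorem. For (ii), apply \eqref{estimate} to the section multiplied by a cut-off function equal to $1$ near $K'$.

For (iii), write $Z^1(X)=\dbar\ec^0(X)\oplus N$ with $\dim N<\infty$, and let $F$ be the closure of $\dbar\ec^0(X)|_G$ in $Z^1(G)$. The subspace $F+N|_G$ is closed, and it is dense by Corollary \ref{runge}. So it is equal to $Z^1(G)$.
\end{proof}

\section{Finite dimensional cohomology and pseudoconvex exhaustions}

In this section we assume that $\dim H^1(X,E)<\infty$. Fix a compact set $K$, let $K'$ be as in Proposition \ref{finite}, and choose a full open set $G$ with $K'\subset G\Subset X$.

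Let $\Omega$ be the set of points of $G$ having a neighborhood $V\subset G$ with the following property: there are a compact set $L\subset G$, an integer $m$ and a constant $C$ such that
\begin{equation}\label{Omega}
\sup_V|u|\leq C\big(\|u\|_{0,K}+\|\dbar u\|_{m,L}\big)\qquad\text{for all }u\in\ec^0(X).
\end{equation}
The set $\Omega$ is open, contains the interior of $K$, and is relatively compact in $X$.

\begin{lem}\label{exact}
For every $f\in Z^1(G)$ there are $\nu\in Z^1(X)$ and $u\in\ec^0(\Omega)$ such that $\dbar u=f-\nu$ on $\Omega$.
\end{lem}

\begin{proof}
Take $\nu$ and $u_j$ as in Proposition \ref{finite}(iii). The forms $\dbar u_j$ are bounded in every $C^m$ norm on every compact subset of $G$, and in particular on $K'$. By \eqref{estimate}, after subtracting global holomorphic sections we may assume that $(u_j)$ is bounded on $K$. By \eqref{Omega} it is then locally bounded on $\Omega$. A subsequence converges in the sense of distributions on $\Omega$ to a solution $u$ of $\dbar u=f-\nu$, and $u$ is smooth by elliptic regularity.
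\end{proof}

We use the following classical fact \cite[Theorem 4.1.25]{Ho}. If an open set $W\subset\cb^2$ is not pseudoconvex, there are a point $p\in\pa W$ and a real quadratic polynomial $\varrho$ such that $\varrho(p)=0$, $d\varrho(p)\neq0$, the Levi form of $\varrho$ is negative on the complex tangent line at $p$, and $W$ contains $\{\varrho<0\}$ near $p$. In suitable holomorphic coordinates centered at $p$ we have
$$\varrho=\operatorname{Re}z_1+\sum a_{jk}z_j\ol z_k+o(|z|^2),\qquad a_{22}<0.$$
Hence, for all small $r>0$,
\begin{equation}\label{discs}
\{(-t,z_2)~|~0\leq t\leq r,\ |z_2|\leq r\}\setminus\{(0,0)\}\subset W.
\end{equation}

\begin{prop}\label{pseudoconvex}
The set $\Omega$ is locally pseudoconvex in $X$.
\end{prop}

\begin{proof}
Suppose that $W=\Omega\cap B$ is not pseudoconvex for some coordinate ball $B$, and choose $p$ and coordinates as in \eqref{discs}. The disc $\{z_1=0,\ |z_2|\leq r\}$ lies in $\ol B$, so its center $p$ is not on $\pa B$, by the maximum principle. Thus $p\in B$ and $p\notin\Omega$. We trivialize $E$ holomorphically near $p$ and distinguish two cases.

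\smallskip
\emph{First case: $p\in G$.} Choose $r$, and then $r'$, so small that
$$L=\{|z_1|\leq2r',\ |z_2|\leq2r\}\subset G,\qquad \Gamma=\{|z_1|\leq r',\ |z_2|=r\}\subset\Omega.$$
Put $P=\{|z_1|\leq r',\ |z_2|\leq r\}$ and let $u\in\ec^0(X)$. By the Dolbeault lemma with interior estimates, there is a solution $v$ of $\dbar v=\dbar u$ near $P$ such that $\|v\|_{0,P}\leq C\|\dbar u\|_{m,L}$, with $C$ and $m$ independent of $u$. The maximum principle in $z_2$, applied to $u-v$, gives
$$\|u\|_{0,P}\leq C'\big(\|u\|_{0,\Gamma}+\|\dbar u\|_{m,L}\big).$$
The compact set $\Gamma$ is covered by finitely many open sets on which an estimate \eqref{Omega} holds. So such an estimate holds on $P$, and $p\in\Omega$. This is a contradiction.

\smallskip
\emph{Second case: $p\notin G$.} The Bochner--Martinelli form
$$\beta=\frac{\ol z_1\,d\ol z_2-\ol z_2\,d\ol z_1}{|z|^4}$$
satisfies $\dbar\beta=0$ and $z_1\beta=\dbar(\ol z_2/|z|^2)$ away from $p$. Let $e$ be the first vector of the local frame of $E$, and let $\chi$ be a cut-off function supported in the chart and equal to $1$ near $p$. The form $\dbar\chi\wedge\beta\,e$ extends by zero to an element of $\ec^2(X)$. By \eqref{top} it is equal to $\dbar g$ with $g\in\ec^1(X)$. Then $f=\chi\beta e-g$ is $\dbar$-closed on $X\setminus\{p\}$, which contains $G$.

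By Lemma \ref{exact}, $f-\nu$ is exact on $\Omega$ for some $\nu\in Z^1(X)$. The form $g+\nu$ is smooth and closed near $p$, so it is exact on a small ball $B_0$ centered at $p$. Taking components along $e$, we obtain a smooth function $u$ on $\Omega\cap B_0$ with $\dbar u=\beta$. The function
$$F=\frac{\ol z_2}{|z|^2}-z_1u$$
is holomorphic on $\Omega\cap B_0$, and $F(0,z_2)=1/z_2$. For small $r$, \eqref{discs} shows that
$$I(t)=\int_{|z_2|=r}F(-t,z_2)\,dz_2$$
is continuous on $[0,r]$ and, by Cauchy's theorem, vanishes for $t>0$. But $I(0)=2\pi i$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exhaustion}]
Let $W\Subset X$ be a domain and take $K=\ol W$. The component of $\Omega$ containing $W$ is a relatively compact locally pseudoconvex domain. Since $W$ is arbitrary, the sequence $(D_j)$ is obtained by induction.
\end{proof}

\section{Positive currents in locally pseudoconvex domains}

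In this section $D\Subset X$ is a locally pseudoconvex domain, and no assumption is made on the cohomology of $X$. We use Richberg's theorem \cite{Ri} in the following form (see \cite[\S2]{De}). Let $\omega$ be a Hermitian form and $\psi$ a continuous function with $\ddb\psi\geq\gamma$, where $\gamma$ is a continuous real $(1,1)$-form. Then there is a smooth function $\psi'$ with $|\psi'-\psi|\leq1$ and $\ddb\psi'\geq\gamma-\omega$.

The first lemma is standard; compare \cite{El}.

\begin{lem}\label{quasi}
There are a Hermitian form $\omega_0$ near $\ol D$ with $\pa\dbar\omega_0=0$ and a smooth exhaustion function $\psi\geq2$ on $D$ such that $\ddb\psi\geq-\omega_0$.
\end{lem}

\begin{proof}
Let $\omega_1$ be a Hermitian form on $X$. Choose a smoothly bounded domain $G$ with $\ol D\subset G\Subset X$, and a point $x_0\in G\setminus\ol D$. The elliptic operator $v\mapsto-\ddb v\wedge\omega_1/\omega_1^2$ has no term of order zero, so it has a positive Dirichlet Green function on $G$. The function $g=g(x_0,\cdot)$ solves the adjoint equation $\pa\dbar(g\omega_1)=0$ away from $x_0$. We take for $\omega_0$ a large multiple of $g\omega_1$.

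Choose finitely many triples of concentric coordinate balls $B_j'\Subset B_j\Subset B_j''$ such that the $B_j'$ cover $\pa D$. Choose smooth functions $\tau_j$ equal to $0$ on $B_j'$ and to $-1$ near $\pa B_j$. Let $\psi_j$ be minus the logarithm of the Euclidean distance to the boundary of $D\cap B_j''$. It is continuous and plurisubharmonic. On $D\cap\ol B_j$ it differs by a bounded function from $-\log\operatorname{dist}_{\omega_1}(\cdot,\pa D)$. For $x\in D$ put
$$\psi(x)=\max\big(\{M'\}\cup\{\psi_j(x)+M\tau_j(x)~|~x\in B_j\}\big).$$
If $M$, and then $M'$, are large, the $j$-th term is strictly smaller than another one at each point of $D\cap\pa B_j$. Hence $\psi$ is a continuous exhaustion function with $\ddb\psi\geq-C\omega_1$. It remains to apply Richberg's theorem.
\end{proof}

Set $\rho=\log\psi$ and
\begin{align*}
\omega&=2\omega_0+\ddb(\psi-\rho)\\
&=(1+\psi^{-1})\,\omega_0+(1-\psi^{-1})(\omega_0+\ddb\psi)+i\pa\rho\wedge\dbar\rho.
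\end{align*}
The three terms in the last line are semi-positive. So $\omega$ is a Hermitian form on $D$ with
$$\pa\dbar\omega=0,\qquad\omega\geq\omega_0,\qquad\omega\geq i\pa\rho\wedge\dbar\rho,\qquad-\omega\leq\ddb\psi\leq2\omega.$$
In particular $d\rho$ and $\ddb\rho=\psi^{-1}\ddb\psi-i\pa\rho\wedge\dbar\rho$ are bounded with respect to $\omega$.

For a real $(1,1)$-form $\alpha$ put $\tr\alpha=\alpha\wedge\omega/\omega^2$, and normalize the pointwise norm by $|\omega|=1$. Diagonalizing $\alpha$, we get
\begin{equation}\label{signature}
|\alpha|^2\omega^2=2(\tr\alpha)^2\omega^2-\alpha\wedge\alpha.
\end{equation}
Let $Pv=\tr(\ddb v)$. In the next two proofs functions are real valued, and $L^p$ norms on $D$ are taken with respect to $\omega^2$. The following lemma is a variant of Yau's $L^2$ Liouville theorem \cite{Ya}.

\begin{lem}\label{dense}
The space $P(C_c^\infty(D))$ is dense in $L^2(D)$.
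\end{lem}

\begin{proof}
Let $h\in L^2(D)$ be orthogonal to this space. It is smooth by elliptic regularity. For $g\in C_c^\infty(D)$ we have
$$h\,\ddb(gh)=\tfrac12\ddb(gh^2)-g\,i\pa h\wedge\dbar h+\tfrac12h^2\,\ddb g.$$
Multiply by $\omega$ and integrate. The left side gives $0$ by orthogonality, and the first term on the right gives $0$ because $\pa\dbar\omega=0$. Thus
$$\int_Dg\,i\pa h\wedge\dbar h\wedge\omega=\frac12\int_Dh^2\,\ddb g\wedge\omega.$$
Take $g=g_k=\chi(\rho-k)$, where $0\leq\chi\leq1$, $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. The right side is at most $C\int_{\{\rho\geq k\}}h^2\omega^2$, which tends to $0$. Hence $h$ is constant.

If $h\neq0$, the volume of $(D,\omega)$ is finite, and
$$\int_Di\pa g_k\wedge\dbar g_k\wedge\omega_0\leq\int_Di\pa g_k\wedge\dbar g_k\wedge\omega\leq C\int_{\{\rho\geq k\}}\omega^2\longrightarrow0.$$
But $g_k$ has compact support in $D$ and tends to $1$ on $D$. This contradicts the Poincar\'e inequality for functions supported in the compact subset $\ol D$ of the connected non-compact manifold $X$.
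\end{proof}

\begin{prop}\label{index}
Let $U\Subset D$ be open. Then either there is a nonzero closed positive $(1,1)$-current supported in $\ol U$, or there is a plurisubharmonic function $\varphi\in L^1_{loc}(U)$ with $\ddb\varphi\geq\omega$.
\end{prop}

\begin{proof}
Let $\Theta$ be the convex set of smooth semi-positive $(1,1)$-forms $\theta$ with compact support in $U$ and $\int\theta\wedge\omega=1$. Consider the set $\ddb\Theta$ in the Banach space of continuous real $4$-forms on $\ol U$. If $0$ is not in its closure, the Hahn--Banach theorem gives a real distribution $\varphi$ on $U$ with $\langle\varphi,\ddb\theta\rangle\geq1$ for all $\theta\in\Theta$. This means that $\ddb\varphi\geq\omega$, so $\varphi$ is represented by a plurisubharmonic function.

Otherwise there are $\theta_j\in\Theta$ such that $\ddb\theta_j\to0$ uniformly. After passing to a subsequence, $\theta_j$ converges weakly to a positive current $T$ of mass $1$ supported in $\ol U$. Let us show that $T$ is closed.

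The functions $a_j=\tr\theta_j$ are bounded in $L^1$ and converge weakly to a measure $a$ on $\ol U$. Let $Q$ be a properly supported real parametrix of the elliptic operator $P$, so that $PQ=I+R$ with $R$ smoothing and properly supported. The functions $Qa_j$ and $Ra_j$ are smooth and supported in a fixed compact subset of $D$. Since $Q$ has order $-2$, the sequence $(Qa_j)$ is bounded in $L^1$. Moreover $Ra_j\to Ra$ in $L^2$.

Fix $\varepsilon>0$. By Lemma \ref{dense} there is $v_0\in C_c^\infty(D)$ with $\|Pv_0-Ra\|_{L^2}\leq\varepsilon$. Put
$$v_j=v_0-Qa_j,\qquad\alpha_j=\theta_j+\ddb v_j.$$
Then $\tr\alpha_j=Pv_0-Ra_j$, so $\limsup\|\tr\alpha_j\|_{L^2}\leq\varepsilon$. All these forms have compact support in $D$. Stokes' formula and the inequality $\theta_j\wedge\theta_j\geq0$ give
$$\int\alpha_j\wedge\alpha_j=\int\theta_j\wedge\theta_j+2\int v_j\,\ddb\theta_j\geq2\int v_j\,\ddb\theta_j.$$
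The last integral tends to $0$, because $(v_j)$ is bounded in $L^1$. By \eqref{signature},
$$\limsup\|\alpha_j\|_{L^2}^2\leq2\varepsilon^2.$$
For a test $1$-form $\gamma$ on $D$ we have $\int\theta_j\wedge d\gamma=\int\alpha_j\wedge d\gamma$. Hence $|\langle T,d\gamma\rangle|\leq C_\gamma\varepsilon$, where $C_\gamma$ does not depend on $\varepsilon$. Letting $\varepsilon\to0$, we get $dT=0$.
\end{proof}

The function $\varphi$ may have poles. On compact manifolds one removes them by the methods of Demailly \cite{De} and Demailly--P\u aun \cite{DP}. We give a proof for our situation, with the gluing of B\l ocki and Ko\l odziej \cite{BK}.

\begin{lem}\label{smooth}
Let $U$ be an open subset of $X$ which contains no compact complex curve. Let $\varphi\in L^1_{loc}(U)$ be plurisubharmonic, with $\ddb\varphi\geq\omega$ for some Hermitian form $\omega$ on $U$. Then every open set $U_0\Subset U$ carries a smooth strictly plurisubharmonic function.
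\end{lem}

\begin{proof}
After shrinking $U$ we may assume that $\varphi\leq0$. Choose finitely many concentric balls $B_j'\Subset B_j$, relatively compact in charts $z^{(j)}$ of $U$, such that the $B_j'$ cover $\ol U_0$. Choose smooth functions $\tau_j\leq0$ equal to $0$ on $B_j'$ and to $-1$ near $\pa B_j$. Fix a small $r>0$. For $0<\varepsilon\leq r$ and $x$ near $\ol B_j$, put
$$\varphi_{j,\varepsilon}(x)=\sup\{\varphi(y)~|~|z^{(j)}(y)-z^{(j)}(x)|\leq\varepsilon\}.$$
These functions are continuous in $x$, and convex and increasing in $\log\varepsilon$. They satisfy $\ddb\varphi_{j,\varepsilon}\geq\kappa\omega$ with $\kappa>0$ independent of $\varepsilon$. Hence there is $b>0$, independent of $\varepsilon$, such that the functions
$$f_j=\varphi_{j,\varepsilon}+b\tau_j$$
are strictly plurisubharmonic.

There is $A>1$ such that $\varphi_{j,\varepsilon}\leq\varphi_{k,A\varepsilon}$ on $\ol B_j\cap\ol B_k$ for small $\varepsilon$. By convexity in $\log\varepsilon$, and since $\varphi_{k,r}\leq0$,
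\begin{equation}\label{charts}
\varphi_{j,\varepsilon}\leq(1-\lambda)\varphi_{k,\varepsilon}\quad\text{on }\ol B_j\cap\ol B_k,\qquad\lambda=\frac{\log A}{\log(r/\varepsilon)}.
\end{equation}

Fix $c>0$ with $3c\log A<b$, and let $Y$ be the set where the Lelong number of $\varphi$ is at least $c/3$. By Siu's theorem \cite{Siu1}, $Y$ is an analytic subset of $U$ of dimension at most $1$. It contains no compact curve, so it is Stein, and it has a Stein neighborhood by \cite{Siu2}. Hence there are an open set $W\Subset U$ containing $Y\cap\ol U_0$ and a smooth strictly plurisubharmonic function $\varphi_0$ near $\ol W$.

As $\varepsilon$ decreases to $0$, the continuous functions $(\varphi_{k,r}-\varphi_{k,\varepsilon})/\log(r/\varepsilon)$ decrease to the Lelong number of $\varphi$. By compactness, for small $\varepsilon$ and all $k$,
\begin{equation}\label{lelong}
\varphi_{k,\varepsilon}\geq\frac c2\log\varepsilon\quad\text{on }(\ol U_0\setminus W)\cap\ol B_k.
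\end{equation}
Put $f_0=\varphi_0+c\log\varepsilon$. For $x\in U_0$, let $\Phi(x)$ be the maximum of the numbers $f_j(x)$ with $x\in B_j$, together with $f_0(x)$ if $x\in W$. We claim that, for small $\varepsilon$, each of these functions is strictly dominated by another one on the boundary of its domain. Let $x\in U_0$ and choose $k$ with $x\in B_k'$, so that $f_k(x)=\varphi_{k,\varepsilon}(x)$.

\begin{itemize}
\item If $x\in\pa W$, then $f_0(x)<f_k(x)$ by \eqref{lelong}.
\item If $x\in\pa B_j$ and $\varphi_{k,\varepsilon}(x)\geq2c\log\varepsilon$, then \eqref{charts} gives $\varphi_{j,\varepsilon}(x)-\varphi_{k,\varepsilon}(x)\leq3c\log A<b$. So $f_j(x)<f_k(x)$.
\item If $x\in\pa B_j$ and $\varphi_{k,\varepsilon}(x)<2c\log\varepsilon$, then $x\in W$ by \eqref{lelong}, and \eqref{charts} gives $f_j(x)\leq\frac32c\log\varepsilon<f_0(x)$.
\end{itemize}

All these inequalities hold for $\varepsilon$ small independently of $x$. Thus $\Phi$ is locally a finite maximum of continuous strictly plurisubharmonic functions. Richberg's theorem completes the proof.
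\end{proof}

\begin{proof}[Proof of Theorem \ref{alternative}]
Choose $U'$ with $U\Subset U'\Subset D$. Proposition \ref{index} gives a function $\varphi$ on $U'$ with $\ddb\varphi\geq\omega$. There is no compact curve in $D$, since its current of integration would be closed and positive. So Lemma \ref{smooth} applies.
\end{proof}

\section{Characterization of Stein surfaces}

We use the theorem of Stein \cite{St}: an increasing union of Stein manifolds, each of which is Runge in the next one, is Stein. For $E=\oc$ and vanishing cohomology, the next proposition is due to Markoe \cite{Mar} and Silva \cite{Sil}.

\begin{prop}\label{union}
Assume that $X$ is the union of Stein domains $D_1\Subset D_2\Subset\cdots$, and that $\dim H^1(X,E)<\infty$. Then $X$ is Stein.
\end{prop}

\begin{proof}
Let $W\Subset X$ be a domain, put $K=\ol W$, and let $K'$ be as in Proposition \ref{finite}. Choose $i$ with $K'\subset D_i$. For $j\geq i$ let $\widehat K_j$ be the $\oc(D_j)$-hull of $K$, and let $U_j$ be the component of the interior of $\widehat K_j$ which contains $W$. The sets $U_j$ increase with $j$.

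The interior of $\widehat K_j$, and hence $U_j$, is Stein and Runge in $D_j$. Indeed, let $L$ be a compact subset of this interior, with $\oc(D_j)$-hull $\widehat L$. Let $\Phi_t$ be the composition of the flows of finitely many holomorphic vector fields which span the tangent bundle near $\widehat K_j$. For small $t$ we have $\Phi_t(L)\subset\widehat K_j$. The Oka--Weil theorem, applied to $F\circ\Phi_t$ for $F\in\oc(D_j)$, gives $\Phi_t(\widehat L)\subset\widehat K_j$. So $\widehat L$ lies in the interior of $\widehat K_j$.

We claim that $U_j\subset D_i$ for all $j\geq i$. If not, let $V$ be the component of $U_j\cap D_i$ containing $W$. Since $U_j$ is connected, there is a sequence in $V$ which converges to a point of $U_j\cap\pa D_i$. Since $D_i$ is Stein, some $s\in H^0(D_i,E)$ is unbounded on this sequence. By Proposition \ref{finite}(ii), $s$ is the uniform limit on $K$ of sections $h_k\in H^0(X,E)$. Finitely many elements of $H^0(D_j,E^*)$ generate $E^*$ near $\widehat K_j$. Pairing them with $h_k$, we see that $(h_k)$ converges uniformly on $\widehat K_j$. The limit is a bounded holomorphic section on $U_j$. It equals $s$ on $W$, hence on $V$. This contradiction proves the claim.

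For $j\geq l\geq i$ we now have $U_j\subset D_l\subset D_j$, so $U_j$ is Runge in $D_l$. It follows that $U=\bigcup_jU_j$ is a relatively compact Stein domain which contains $W$ and is Runge in $D_l$ for every $l\geq i$. Since $W$ is arbitrary, we can exhaust $X$ by such domains $U^{(1)}\Subset U^{(2)}\Subset\cdots$. Each $U^{(k)}$ is Runge in some $D_l$ containing $U^{(k+1)}$, hence in $U^{(k+1)}$. Therefore $X$ is Stein.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that $X$ is Stein. Then $H^1(X,E)=0$ for all $E$. If $\varphi$ is smooth and strictly plurisubharmonic on $X$, a closed positive $(1,1)$-current $T$ with compact support satisfies $\langle T,\ddb\varphi\rangle=0$, so $T=0$.

Conversely, assume (ii), and let $(D_j)$ be given by Theorem \ref{exhaustion}. By Theorem \ref{alternative}, applied to $D_{j+1}\Subset D_{j+2}$, there is a smooth strictly plurisubharmonic function $\varphi$ near $\ol D_j$. Let $\psi$ be the function of Lemma \ref{quasi} for $D_j$. For large $C$, the function $\psi+C\varphi$ is a strictly plurisubharmonic exhaustion of $D_j$. So $D_j$ is Stein by Grauert's theorem \cite{Gr}, and Proposition \ref{union} shows that $X$ is Stein.
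\end{proof}

It remains to exclude closed positive currents. For this we solve $\dbar$ with compact support twice.

\begin{lem}\label{currents}
Let $T$ be a closed positive $(1,1)$-current with compact support in $X$.

(i) If $H^{1,1}(X)=0$, then $T=d\gamma$ for a real current $\gamma$ with compact support.

(ii) If $T=d\gamma$ for such a current $\gamma$, and if $H^{2,1}(X)=0$, then $T=0$.
\end{lem}

\begin{proof}
(i) By Corollary \ref{runge}(ii), $T=\dbar\sigma$ for a $(1,0)$-current $\sigma$ with compact support. Since $\dbar\pa\sigma=-\pa T=0$, the current $\pa\sigma$ is a holomorphic $2$-form with compact support, so it is zero. Thus $T=d\sigma$, and we take $\gamma=\operatorname{Re}\sigma$.

(ii) Write $\gamma=\eta+\ol\eta$ with $\eta$ of type $(0,1)$. Since $d\gamma$ is of type $(1,1)$, we have $\dbar\eta=0$. By Corollary \ref{runge}(ii), $\eta=\dbar w$ for a distribution $w$ with compact support. Then
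$$T=\pa\dbar w+\dbar\pa\ol w=\ddb(2\operatorname{Im}w).$$
So $\operatorname{Im}w$ is a plurisubharmonic function with compact support. It vanishes by the maximum principle, and $T=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The condition is necessary by Theorem B. If it holds, Lemma \ref{currents} shows that every closed positive $(1,1)$-current with compact support is zero. Moreover $H^1(X,\Omega^1_X)=0$. So $X$ is Stein by Theorem \ref{general}. Finally, Serre's hypothesis includes $H^{2,2}(X)=0$, which forces $X$ to be non-compact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{single}]
Only sufficiency needs a proof. Let $T$ be a closed positive $(1,1)$-current with compact support. By Theorem \ref{general} it is enough to show that $T=0$.

In case (i), $T=d\gamma$ by Lemma \ref{currents}(i). Hence $\langle T,\omega\rangle=0$ for a K\"ahler form $\omega$, and $T=0$.

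In case (ii), $X$ is non-compact. The exponential sequence shows that $\Omega^2_X$ is trivial, so $H^{2,1}(X)\cong H^{0,1}(X)=0$. By Poincar\'e duality $H^2_c(X,\mathbb R)=0$, so $T=d\gamma$ with $\gamma$ compactly supported. Lemma \ref{currents}(ii) gives $T=0$.
\end{proof}

\bigskip
\noindent{\bf Remarks:}

\begin{enumerate}
\item The condition on $H^{1,1}(X)$ cannot be removed from Theorem \ref{main}. The blow-up of $\cb^2$ at a point satisfies $H^{0,1}=H^{2,1}=0$ and is not Stein. We leave open whether the condition on $H^{2,1}(X)$ can be removed when $X$ is not K\"ahler.

\item In Theorem \ref{general}, closed positive currents cannot be replaced by compact curves. A non-compact toroidal group of dimension $2$ contains no compact curve and has no nonconstant holomorphic function. Its Dolbeault cohomology is nevertheless finite dimensional when its periods satisfy a Diophantine condition, by a theorem of Vogt (see \cite{OT}).

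\item The cohomological hypothesis of Theorem \ref{general} cannot be replaced by the conclusion of Theorem \ref{exhaustion}. Wold's long $\cb^2$ \cite{Wo} is an increasing union of Stein domains, so it carries no closed positive $(1,1)$-current with compact support other than $0$, but it is not Stein.

\item The dimension is used in an essential way twice. In sections 1 and 2, the group $H^1$ is the one just below the top degree. In section 3, the identity \eqref{signature} expresses the Lorentzian signature of the wedge product on $(1,1)$-forms. We make no claim in higher dimension.

\item All the cohomology groups in this paper are analytic. The vanishing of the algebraic groups $H^q(X,\Omega^p_X)$ on an algebraic surface, studied in \cite{Ku}, is a different hypothesis.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007), 2089--2093.

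\bibitem{Bu} N. Buchdahl, \emph{On compact K\"ahler surfaces}, Ann. Inst. Fourier \textbf{49} (1999), 287--302.

\bibitem{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159} (2004), 1247--1274.

\bibitem{El} G. Elencwajg, \emph{Pseudo-convexit\'e locale dans les vari\'et\'es k\"ahl\'eriennes}, Ann. Inst. Fourier \textbf{25} (1975), 295--314.

\bibitem{Gr} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 460--472.

\bibitem{HL} R. Harvey and H. B. Lawson, \emph{An intrinsic characterization of K\"ahler manifolds}, Invent. Math. \textbf{74} (1983), 169--198.

\bibitem{Ho} L. H\"ormander, \emph{Notions of convexity}, Progress in Math. 127, Birkh\"auser, 1994.

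\bibitem{Lam} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier \textbf{49} (1999), 263--285.

\bibitem{La} H. B. Laufer, \emph{On sheaf cohomology and envelopes of holomorphy}, Ann. of Math. \textbf{84} (1966), 102--118.

\bibitem{LS} C. Laurent-Thi\'ebaut and M.-C. Shaw, \emph{Solving $\dbar$ with prescribed support on Hartogs triangles in $\cb^2$ and $\cb\mathbb P^2$}, Trans. Amer. Math. Soc. \textbf{371} (2019), 6531--6546.

\bibitem{Mal} B. Malgrange, \emph{Faisceaux sur des vari\'et\'es analytiques r\'eelles}, Bull. Soc. Math. France \textbf{85} (1957), 231--237.

\bibitem{Mar} A. Markoe, \emph{Runge families and inductive limits of Stein spaces}, Ann. Inst. Fourier \textbf{27} (1977), 117--127.

\bibitem{Ku} N. Mohan Kumar, \emph{Affine-like surfaces}, J. Algebraic Geom. \textbf{2} (1993), 689--703.

\bibitem{OT} A. Otiman and M. Toma, \emph{Hodge decomposition for Cousin groups and for Oeljeklaus--Toma manifolds}, arXiv:1811.02541.

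\bibitem{Pe} Th. Peternell, \emph{Hodge-Kohomologie und Steinsche Mannigfaltigkeiten}, in Complex Analysis (Wuppertal), Aspects Math. E17, Vieweg, 1991, 235--246.

\bibitem{Ri} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. \textbf{175} (1968), 257--286.

\bibitem{Se1} J.-P. Serre, \emph{Quelques probl\`emes globaux relatifs aux vari\'et\'es de Stein}, Colloque sur les fonctions de plusieurs variables, Bruxelles, 1953, 57--68.

\bibitem{Se2} J.-P. Serre, \emph{Un th\'eor\`eme de dualit\'e}, Comment. Math. Helv. \textbf{29} (1955), 9--26.

\bibitem{Sib} N. Sibony, \emph{Levi problem in complex manifolds}, Math. Ann. \textbf{371} (2018), 1047--1067.

\bibitem{Sil} A. Silva, \emph{Rungescher Satz and a condition for Steinness for the limit of an increasing sequence of Stein spaces}, Ann. Inst. Fourier \textbf{28} (1978), 187--200.

\bibitem{Siu1} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. \textbf{27} (1974), 53--156.

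\bibitem{Siu2} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. \textbf{38} (1976), 89--100.

\bibitem{St} K. Stein, \emph{\"Uberlagerungen holomorph-vollst\"andiger komplexer R\"aume}, Arch. Math. \textbf{7} (1956), 354--361.

\bibitem{Wo} E. F. Wold, \emph{A long $\cb^2$ which is not Stein}, Ark. Mat. \textbf{48} (2010), 207--210.

\bibitem{Ya} S.-T. Yau, \emph{Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J. \textbf{25} (1976), 659--670.

\bibitem{Zh1} J. Zhang, \emph{Threefolds with vanishing Hodge cohomology}, Trans. Amer. Math. Soc. \textbf{357} (2005), 1977--1994.

\bibitem{Zh2} J. Zhang, \emph{Algebraic manifolds with vanishing Hodge cohomology}, lecture abstract, Institute for Mathematical Sciences, National University of Singapore.

\end{thebibliography}

\end{document}
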